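# Deciding Rational Solvability: Using Size Bounds for Closed Forms of Algebraic Differential Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm which decides whether an algebraic ordinary differential equation of arbitrary order has a *rational general solution*. More generally, for a rational vector field on a variety of any dimension, it decides whether the general trajectory is a *rational curve*, and if so, it computes a parametrization. This settles the genus zero case of Poincaré's decision problem in all dimensions. The difficulty is to bound the degree of a closed form that is not yet known. We show that the existence of a closed form implies *size bounds* for all runs of the system, that these bounds can be computed without the closed form, and that they limit the number of its poles.

## 1 Introduction

There are several procedures to find rational general solutions of algebraic ordinary differential equations (ODEs), see the survey [6]. They are complete for important classes of *first-order* equations [7, 15, 22]. For higher orders, one can search for solutions of a given degree [10], but one does not know when to stop. The same obstacle occurs in Poincaré's problem [17] of deciding whether the trajectories of a polynomial vector field are algebraic curves. Here, the algorithms and degree bounds for curves of prescribed genus concern the *plane* [8, 9, 16].

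In this paper, we solve the first problem for all orders, and the second one for genus zero in all dimensions (Thm. 21). We need no assumptions on the singularities. To the best of our knowledge, these problems were open from order two and from dimension three onwards, respectively. Our running example is the equation

$$x' \;=\; \frac{x}{2t} - x^2. \tag{1}$$

Its general trajectory is the rational curve $t = w^2$, $x = \frac{3w}{2(w^3+c)}$, where $c$ is a constant. If one replaces the coefficient $\frac12$ in (1) by $\frac ab - 1$ for coprime $a,b>0$, then the denominator $w^3+c$ becomes $w^a+c$. So the degree of a closed form cannot be bounded by the degree of the equation. Moreover, the poles move with $c$, so they cannot be located by inspecting the coefficients.

Our approach resembles an idea of Lommen and Giesl [13] from the analysis of integer programs. They infer the sizes of a loop's variables by taking a closed form and instantiating its counter by a runtime bound. We connect closed forms and sizes in both directions. If a closed form exists, then it yields size bounds in terms of the runtime, and it admits only finitely many growth exponents. Instantiating its parameter shows that every pole contributes to these exponents. On the other hand, the exponents can be computed from the differential equation alone, by a quantifier elimination theorem of Scanlon [20]. Finally, a system of linear equations lifts this local information to a global bound on the number of poles.

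*Structure.* Sect. 2 defines closed forms and derives the linear equations for their poles. In Sect. 3, we infer size bounds from closed forms, and Sect. 4 shows how to compute them when no closed form is given. We combine these results to a decision procedure in Sect. 5 and compare it with earlier work in Sect. 6. The proofs are collected in App. A.

## 2 Closed Forms and Their Exits

The goal of this section is Lemma 7, which counts the poles of a closed form. We first fix our notation. Let $\mathbb A$ be the field of algebraic numbers. We use standard facts on function fields of one variable [2] and on differential fields [18].

**Definition 1 (Systems).** A *system* $(K,D)$ consists of a finitely generated field extension $K$ of $\mathbb A$ and a derivation $D \neq 0$ of $K$. It is given by

- a transcendence basis $x_1,\dots,x_d$ of $K$,
- the minimal polynomial $P$ of an element $y$ with $K = \mathbb A(x_1,\dots,x_d,y)$ which is integral over $R = \mathbb A[x_1,\dots,x_d]$, and
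- the values $Dx_1,\dots,Dx_d \in K$.

Its field of *first integrals* is $K_0 = \{f \in K \mid Df = 0\}$.

Thus, a system is a non-zero rational vector field on an irreducible variety. An *algebraic ODE* is an equation $G(t,Y_0,\dots,Y_n) = 0$, where $Y_i$ stands for the $i$-th derivative of the unknown function and $G$ is an irreducible polynomial over $\mathbb A$ in which $Y_n$ occurs. It corresponds to the system where $K$ is the function field of the hypersurface $G=0$, $Dt = 1$, and $DY_i = Y_{i+1}$ for $i<n$.

Multiplying $D$ by an element of $K^\times$ does not change the trajectories. So after renumbering and rescaling, we always assume that $t = x_1$ satisfies $Dt = 1$. For algebraic ODEs, no rescaling is needed.

We fix a non-zero multiple $q \in R$ of the discriminant of $P$ such that $q \cdot Dx_i \in R[y]$ for all $i$. Let
$$\mathcal V = \{x_1,\dots,x_d,y,q^{-1}\} \qquad\text{and}\qquad A = \mathbb A[\mathcal V].$$
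Since the discriminant is invertible in $R[q^{-1}]$, the ring $A$ is the integral closure of $R[q^{-1}]$ in $K$, and $D(A) \subseteq A$. One can regard $q \neq 0$ as the guard of the system.

A closed form expresses the variables as rational functions of a parameter $u$. Its coefficients may depend algebraically on the initial values, i.e., they are from the algebraic closure $\overline K$.

**Definition 2 (Rational Closed Forms).** A *closed form* is an $\mathbb A$-algebra homomorphism $\mathtt{cl} : A \to \overline K(u)$ such that $\mathtt{cl}(t) \notin \overline K$ and for all $f \in A$:

1. $\mathtt{cl}(f)$ is defined at $u = 0$ and has the value $f$ there, and
2. $\frac{d}{du}\mathtt{cl}(f) = \mathtt{cl}(Df)\cdot \frac{d}{du}\mathtt{cl}(t)$.

Its *degree* is the largest degree of the rational functions $\mathtt{cl}(x)$ with $x \in \mathcal V$. It is *explicit* if $\mathtt{cl}(t) = t+u$.

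So a closed form exists iff the trajectory through the generic point is a rational curve. It is explicit if the curve is parametrized by the time $t$. The next lemma restates this in terms of $K_0$, which is algebraically closed in $K$.

**Lemma 3 (General Trajectory).**

(a) There is a closed form iff $K$ is finite over $K_0(t)$ and the function field $K/K_0$ has genus $0$.

(b) There is an explicit closed form iff $K = K_0(t)$.

In both cases, the closed form can be chosen with degree $\max_{x \in \mathcal V}\deg(x)$. Here, $\deg(x)$ is the degree of the pole divisor of $x$ in $K/K_0$, and $\deg(0)=0$.

*Example 4.* For (1), we have $K = \mathbb A(t,x)$ and $A = \mathbb A[t,x,t^{-1}]$. Let $w = \sqrt t$ and $c = w\cdot(\frac{3}{2x}-t)$. Then $K_0 = \mathbb A(c^2)$ and $K = K_0(c/w)$. A closed form is given by $\mathtt{cl}(t) = (w+u)^2$ and $\mathtt{cl}(x) = \frac{3(w+u)}{2((w+u)^3+c)}$. There is no explicit closed form, since $[K:K_0(t)] = 2$.

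For the rest of this section, assume that a closed form exists. Let $F$ be the algebraic closure of $K_0$ in $\overline K$. We call the places of $KF/F$ *points*. Above each place $E$ of $K/K_0$, there are $\deg(E)$ conjugate points. At each point, we choose an expansion $KF \subseteq F((z))$ in a local parameter $z$ such that

$$t = b + z^{e} \qquad\text{with } b \in F \text{ and } e \in \mathbb Z\setminus\{0\}. \tag{2}$$

Here, $e<0$ and $b=0$ at the poles of $t$. Then $D$ acts termwise by $Dz^j = \frac je z^{j-e}$, and the order in $z$ coincides with $\operatorname{ord}_E$ on $K$.

**Definition 5 (Exits and Periods).** A place $E$ of $K/K_0$ is an *exit* if some $x \in \mathcal V$ has a pole at $E$. The *(signed) period* $e_E$ of a place $E$ is the number $e$ from (2) for the points above $E$.

So the exits are the finitely many places where a variable becomes infinite or the guard is violated. A branch of the solution returns to itself after $|e_E|$ turns around the corresponding value of $t$. Thus, (2) plays the role that chaining has for loops with periodic rational eigenvalues in [13].

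To relate different exits to each other, we use logarithmic derivatives, as in Darboux's theory of integrability [3].

**Definition 6 (Cofactors).** An element $g \in A$ is a *cofactor* if $g = Dh/h$ for some $h \in K^\times$. Let $\mathcal C$ be the $\mathbb A$-vector space spanned by all cofactors. For $g \in \mathcal C$, let $\operatorname{res}_E(g)$ be the residue of the differential $g\,dt$ at a point above $E$.

We have $\operatorname{res}_E(Dh/h) = \operatorname{ord}_E(h)$. Hence, $\operatorname{res}_E : \mathcal C \to \mathbb A$ is a linear map that does not depend on the choice of the point.

**Lemma 7 (Balance Equations).** Let the system have a closed form, let $E_1,\dots,E_m$ be its exits, and let $k_i = \deg(E_i)$.

(a) If $E$ is not an exit, then $e_E = 1$.

(b) The map $(\operatorname{res}_{E_1},\dots,\operatorname{res}_{E_m})$ is an isomorphism from $\mathcal C$ onto the hyperplane $\{\vec v \in \mathbb A^m \mid \sum_i k_i v_i = 0\}$. In particular, $m = \dim \mathcal C + 1$.

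(c) The vector $(k_1,\dots,k_m)$ is the only solution in $\mathbb A^m$ of
$$\sum_{i=1}^m k_i \cdot \operatorname{res}_{E_i} = 0 \qquad\text{and}\qquad \sum_{i=1}^m k_i\cdot(e_{E_i}-1) = -2. \tag{3}$$

*Example 8.* The exits of (1) are given by $w=0$, $w^3=-c$, and $w = \infty$. Their periods are $2$, $1$, and $-2$. Since $Dt/t = \frac1t$ and $Dx/x = \frac1{2t}-x$ are cofactors, $(\frac 1t, x)$ is a basis of $\mathcal C$. Its residues at the three exits are $(2,0)$, $(0,1)$, and $(-2,-3)$. So (3) becomes
$$2k_1 - 2k_3 = 0, \qquad k_2 - 3k_3 = 0, \qquad k_1 - 3k_3 = -2.$$
The solution $(1,3,1)$ reveals the three moving poles.

## 3 Size Bounds for Systems with Closed Forms

To use Lemma 7, we need the residues and periods at the exits. In this section, we show that they belong to finite sets which are defined without reference to the closed form.

To this end, we consider runs of the system on infinitely small or large time scales. Let $(\mathbb U,\partial)$ be a differential closure of $\mathbb C$. Its field of constants is $\mathbb C$. Let $\mathbb H = \mathbb U((\varepsilon^{\mathbb Q}))$ be the field of Hahn series $H = \sum_j H_j\varepsilon^j$ with $H_j \in \mathbb U$ and well-ordered support in $\mathbb Q$. We apply $\partial$ to each coefficient, so the constants of $\mathbb H$ are $\mathbb H_0 = \mathbb C((\varepsilon^{\mathbb Q}))$. Both $\mathbb H$ and $\mathbb H_0$ are algebraically closed.

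The *size* of $H \neq 0$ is $\|H\| = 2^{-j}$ for the least $j$ with $H_j \neq 0$, and $\|0\|=0$. This is a non-archimedean absolute value with $\|\partial H\| \leq \|H\|$. We write $H \approx H'$ if $\|H-H'\|<1$.

**Definition 9 (Runs).** A *run* with *runtime* $\rho \in \mathbb H_0^\times$ is an $\mathbb A$-algebra homomorphism $\varphi : A \to \mathbb H$ with $\partial\varphi(f) = \rho\cdot\varphi(Df)$ for all $f \in A$. A *clock* is an $s \in \mathbb H$ with $\partial s = 1$ and $\|s\| = 1$.

For every run and every clock, $\varphi(t) - \rho s$ is constant. So intuitively, the run follows a trajectory for a time span of length $\|\rho\|$.

**Definition 10 (Rates and Exponents).** Let $\varphi$ be a run with runtime $\rho$, let $s$ be a clock, and let $a \in \mathbb C$.

- An element $g \in A$ has the *rate* $a$ w.r.t. $\varphi$ and $s$ if $s\rho\,\varphi(g) \approx a$.
- An element $H \in \mathbb H^\times$ has the *exponent* $a$ w.r.t. $s$ if $s\,\partial H/H \approx a$.

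We call $g\in A$ *tame* if it satisfies the size bound
$$\|\varphi(g)\| \;\leq\; 1/\|\rho\| \tag{4}$$
for all runs, and if it has only finitely many rates, taken over all runs and clocks. Let $\mathcal E$ be the set of all exponents of non-zero elements of the form $\varphi(x)$ or $\varphi(x)-\varphi'(x)$, for all $x \in \mathcal V$, all runs $\varphi,\varphi'$, and all clocks.

So $H$ has the exponent $a$ if it behaves like a constant multiple of $s^a$. Note that runs do not have to be injective. They may follow special trajectories where the closed form degenerates. We cannot exclude these trajectories, because we do not know them in advance. Hence, it is crucial that the following theorem holds for *all* runs.

**Theorem 11 (Size Bounds for All Runs).** If the system has a closed form, then

(a) every $g \in \mathcal C$ is tame, and

(b) $\mathcal E$ is a finite subset of $\mathbb Q$.

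In this case, let $p$ be the least common denominator of the numbers in $\mathcal E$. Next we instantiate the parameter of the closed form, in order to obtain runs that exhibit the local data from Lemma 7.

**Lemma 12 (Instantiating Closed Forms).** Let the system have a closed form, and consider a point above a place $E$, with $z$ and $e$ as in (2). Let $\iota : F \to \mathbb C$ be an embedding over $\mathbb A$, and let $s,r \in \mathbb U$ satisfy $\partial s = 1$ and $r^e = s$. Then
$$\varphi_r\Big(\sum_j f_j z^j\Big) = \sum_j \iota(f_j)\, r^j \varepsilon^j$$
defines a run with runtime $\rho = \varepsilon^e$. Moreover:

(a) An element $g \in A$ satisfies (4) for $\varphi_r$ iff $g\,dt$ has at most a simple pole at the point. If it does and $v \in F$ is the residue, then $g$ has the rate $\iota(v)/e$ w.r.t. $\varphi_r$ and $s$.

(b) For all non-zero $x \in \mathcal V$, we have $\operatorname{ord}_E(x)/e \in \mathcal E$.

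(c) The period $e$ divides $p$.

Part (c) is the reason for including differences of two runs in $\mathcal E$. The period need not be visible in the leading terms of the variables. Subtracting two branches of the same solution exposes the later terms that determine it.

*Example 13.* At the exit $w=0$ of (1), we have $z = w$ and $\rho = \varepsilon^2$. We obtain $\varphi_r(t) = \varepsilon^2 s$ and $\varphi_r(x) = \frac{3}{2\iota(c)}\, r\varepsilon + \dots$, where $r^2 = s$. So $\frac12 \in \mathcal E$, and $(\frac1t,x)$ has the rates $(1,0)$. The other two exits yield the rates $(0,1)$ and $(1,\frac32)$.

## 4 Computing Size Bounds for Arbitrary Systems

The notions of Def. 10 make sense for every system, whether or not it has a closed form. In Sect. 4.1, we show that they are computable. This allows us to compute $\mathcal C$ in Sect. 4.2.

### 4.1 Rates and Exponents

We consider first-order formulas in the language of rings, extended by $\partial$ and the binary relation $\|\cdot\| \leq \|\cdot\|$. The following result is due to Scanlon.

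**Theorem 14 (Quantifier Elimination [20], see also [19] and [1, Ch. 8]).** Let $T$ be the theory of valued differential fields with residue characteristic $0$ where

- $\|\partial H\| \leq \|H\|$ holds for all $H$, and every value is the value of a constant,
- the value group is non-trivial and divisible,
- the residue field is differentially closed w.r.t. the induced derivation, and
- if $f(X,\partial X,\dots,\partial^nX)$ is a differential polynomial over the valuation ring, $\|H\|\leq 1$, $\|f(H)\|<1$, and some partial derivative of $f$ has size $1$ at $H$, then $f$ has a zero $H' \approx H$.

Then $T$ has quantifier elimination and $\mathbb H$ is a model of $T$.

A subset of $\mathbb C^N$ or $\mathbb A^N$ is *constructible* if it is defined by a Boolean combination of polynomial equations over $\mathbb A$. To *compute* the set means to compute such a definition. One can decide whether a constructible set is finite. In that case, its elements are algebraic and can be listed.

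For $g_1,\dots,g_N \in A$, let $\mathcal R(g_1,\dots,g_N)$ be the set of all $\vec a \in \mathbb C^N$ such that for some run and some clock, each $g_i$ has the rate $a_i$.

**Lemma 15 (Computing Rates and Exponents).** For every system and all $g_1,\dots,g_N \in A$, the following sets are constructible and computable:
$$\mathcal E, \qquad \mathcal R(g_1,\dots,g_N), \qquad \Big\{\vec c \in \mathbb A^N \;\Big|\; \sum_i c_i g_i \text{ is tame}\Big\}.$$

### 4.2 Cofactors

Lemma 15 handles finite-dimensional subspaces of $A$. This suffices, because the degree of a cofactor $Dh/h$ is bounded independently of $h$. For polynomial vector fields, this observation goes back to Darboux [3]. We prove it in our setting by combining local bounds on the pole orders.

**Lemma 16 (Bound on Cofactors).** For every system, one can compute a basis of a finite-dimensional $\mathbb A$-vector space $\mathcal W \subseteq A$ which contains all cofactors.

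Now we obtain a converse of Thm. 11 (a).

**Theorem 17 (Cofactors by Size Bounds).** If the system has a closed form, then $\mathcal C = \{g \in \mathcal W \mid g \text{ is tame}\}$.

So we can compute $\mathcal C$ without finding any of the functions $h$, whose degrees are as unknown as the degree of the closed form.

## 5 Completeness of the Search for Closed Forms

We now have finitely many possibilities for the coefficients of the balance equations (3). We do not know which of them occur at the exits, so we try all of them.

**Definition 18 (Candidates).** Let $\mathcal R \subseteq \mathbb A^N$ and $\mathcal E \subseteq \mathbb Q$ be finite, and let $p$ be the least common denominator of $\mathcal E$. A *candidate* is a list $(e_1,\vec a_1),\dots,(e_{N+1},\vec a_{N+1})$, where each $e_i \in \mathbb Z$ divides $p$ and each $\vec a_i$ is from $\mathcal R$, such that
$$\sum_i k_i\, e_i\, \vec a_i = \vec 0 \qquad\text{and}\qquad \sum_i k_i\,(e_i-1) = -2$$
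have exactly one solution $\vec k \in \mathbb A^{N+1}$, and this solution consists of positive integers. The *weight* of the candidate is $\sum_i k_i$. We define
$$B \;=\; \kappa\cdot p\cdot \max\{|a| \mid a \in \mathcal E\},$$
where $\kappa$ is the largest weight of a candidate and $\max\varnothing = 0$.

**Theorem 19 (Lifting Size Bounds to Degree Bounds).** Let the system have a closed form, let $g_1,\dots,g_N$ be a basis of $\mathcal C$, and let $B$ result from $\mathcal R(g_1,\dots,g_N)$ and $\mathcal E$ as in Def. 18. Then there is a closed form of degree at most $B$. If the system has an explicit closed form, then it also has an explicit one of degree at most $B$.

*Example 20.* By Ex. 13, the list $(2,(1,0)),\ (1,(0,1)),\ (-2,(1,\frac32))$ is a candidate for (1). It yields the equations of Ex. 8, so its weight is $5$. This is the number of points where the general trajectory leaves the state space.

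We obtain the following procedure.

1. Compute $\mathcal W$ and the set of its tame elements. If this set is not a vector space, answer "no". Otherwise, compute a basis $g_1,\dots,g_N$ of it.
2. Compute $\mathcal R(g_1,\dots,g_N)$ and $\mathcal E$. Answer "no" unless both are finite and $\mathcal E \subseteq \mathbb Q$.
3. Compute $B$ as in Def. 18.
4. Check whether there is an (explicit) closed form of degree at most $B$, using a template with unknown coefficients.

A *rational general solution* of an algebraic ODE is a generic zero of its general component that lies in $L(t)$ for some field $L$ of constants (see, e.g., [6]). In other words, it is an embedding of $(K,D)$ into $(L(t),\frac{d}{dt})$ over $\mathbb A(t)$.

**Theorem 21 (Completeness Results for Differential Equations).**

(a) For a non-zero rational vector field on an irreducible variety over $\mathbb A$ of any dimension, it is decidable whether the general trajectory is a rational curve. If it is, then a closed form is computable.

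(b) For an algebraic ODE over $\mathbb A$ of any order, it is decidable whether it has a rational general solution. If it has, then such a solution is computable.

It is essential that we ask for the *general* solution. For a polynomial $f$ over $\mathbb Z$, the equations
$$a_i' = 0,\qquad t\,y_i' = a_i\, y_i,\qquad y_i z_i = 1,\qquad f(a_1,\dots,a_n) = 0$$
have a solution in $\mathbb A(t)$ iff $f$ has an integer zero. So as is well known (cf. [4]), the existence of a *particular* rational solution is undecidable for systems of algebraic ODEs.

## 6 Conclusion and Related Work

*Conclusion.* We showed that rational solvability of algebraic differential equations is decidable in every order and dimension. The contributions of the paper are:

(a) A closed form implies size bounds on all runs, including those on degenerate trajectories (Thm. 11).

(b) These size bounds characterize the span of the cofactors and make it computable (Thm. 17).

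(c) Rates and exponents yield a computable bound on the degree of the closed form (Thm. 19), and thus a decision procedure (Thm. 21).

We have not implemented the procedure and we give no bound on its complexity. Moreover, we do not treat trajectories of positive genus. There, a divisor of degree zero need not be principal, so the proof of Lemma 7 fails. Indeed, Lins Neto's examples [12] show that local data cannot bound the degree in genus one.

*Related Work.* The step from closed forms and runtimes to size bounds, and the removal of periodic behavior, have analogues in [13]. There, the closed form is computed first, since the loop belongs to a syntactic class where it always exists. In our setting, its existence is the question.

Feng and Gao [7] decide the existence of rational general solutions for autonomous first-order ODEs. Non-autonomous first-order ODEs are treated by parametrizing the equation [15, 22], and Eremenko [5] proved that the degrees of the rational solutions of such an ODE are bounded. Huang, Ngô, and Winkler [10] reduce parametrizable ODEs of higher order to rational vector fields, but have no general degree bound. Our procedure does not require the equation to be parametrizable.

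Relating degree and genus to local exponents is an idea of Poincaré [17]. Enumerating combinations of local exponents to obtain a degree is also familiar from Kovacic's algorithm for linear ODEs [11]. For non-linear vector fields in the plane, the local data are obtained by resolving singularities [21], and the results of [8, 9, 16] rely on this. These papers also cover higher genus. Resolution is available in dimension three [14], but we do not know of a version for all dimensions. We avoid it by using Scanlon's theorem [20].

## A Proofs

We repeatedly use that elements of a differential field are linearly dependent over its constants iff their Wronskian vanishes. In particular, a differential field $K$ and the constants of any differential extension of $K$ are linearly disjoint over the constants of $K$.

### A.1 Proof of Lemma 3

A closed form is injective by Def. 2 (1). So it extends to an embedding of $K$ into $L(u)$, where $L$ is a copy of $\overline K$. We identify $K$ with its image. Then $D$ is the restriction of the derivation $(\frac{dt}{du})^{-1}\frac{d}{du}$, whose field of constants is $L$. Hence, $K$ and $L$ are linearly disjoint over $K_0$.

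Since $L \subsetneq KL \subseteq L(u)$, the field $KL$ is a rational function field over $L$ by Lüroth's theorem. So $K/K_0$ has transcendence degree $1$. Its genus is $0$, because in characteristic $0$ the genus is invariant under extensions of the constant field. As $K$ is finitely generated and $t \notin K_0$, the field $K$ is finite over $K_0(t)$. If the closed form is explicit, then $KL = L(t)$, and linear disjointness yields $[K:K_0(t)] = [KL:L(t)] = 1$.

Conversely, let $K/K_0$ be a function field of genus $0$. Then $KF = F(w)$ for some $w \in \overline K$ that is transcendental over $F$. Write each $f \in A$ as $f = Q_f(w)$ for a rational function $Q_f$ over $F$, whose degree is $\deg(f)$. We define $\mathtt{cl}(f) = Q_f(w+u)$. This is a homomorphism that satisfies Def. 2 (1), and $\mathtt{cl}(t)$ is not constant.

The extension of $D$ to $KF$ vanishes on $F$. So $Df = Q_f'(w)\,Dw$ and $1 = Q_t'(w)\,Dw$. Thus, $Q_f' = Q_{Df}\cdot Q_t'$, which proves Def. 2 (2). If $K = K_0(t)$, then we choose $w=t$ and obtain an explicit closed form. ∎

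### A.2 Proof of Lemma 7

(a) Consider a point above a place which is not an exit. Then $A \subseteq F[[z]]$, and so $e>0$. Suppose that some $f \in A$ contains a term $z^j$ with $e \nmid j$. Then $D^lf$ contains the term $z^{j-le}$ for every $l \in \mathbb N$. For large $l$, this contradicts $D^lf \in A$. Hence, $A \subseteq F[[z^e]]$ and $KF \subseteq F((z^e))$. As $KF$ contains an element of order $1$, we have $e=1$.

(b) We first show the following for all $h \in K^\times$:
$$Dh/h \in A \quad\text{iff}\quad \text{all zeros and poles of } h \text{ are exits.} \tag{5}$$

Let $Dh/h \in A$ and let $E$ be no exit. By (a), the differential $(Dh/h)\,dt$ is regular above $E$. So its residue $\operatorname{ord}_E(h)$ is $0$.

Now let all zeros and poles of $h$ be exits. As $A$ is a normal Noetherian domain, it suffices to show $Dh/h \in A_{\mathfrak p}$ for each prime ideal $\mathfrak p$ of height one. Let $\nu$ be the valuation of $A_{\mathfrak p}$ and let $\varpi$ be a uniformizer. Since $D(A_{\mathfrak p}) \subseteq A_{\mathfrak p}$, every $f \in K^\times$ satisfies
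$$Df/f \;\in\; \nu(f)\cdot D\varpi/\varpi + A_{\mathfrak p}. \tag{6}$$
If $D\varpi/\varpi \in A_{\mathfrak p}$, we are done. Otherwise, (6) shows $\nu(f)=0$ for all $f \in K_0^\times$. Then $A_{\mathfrak p}$ is the valuation ring of a place of $K/K_0$. This place is no exit, because $\mathcal V \subseteq A_{\mathfrak p}$. So $\nu(h)=0$, and (6) yields $Dh/h \in A_{\mathfrak p}$. This proves (5).

In genus $0$, a divisor is principal iff its degree is $0$. By (5), the residue vectors of the cofactors are therefore exactly the $\vec v \in \mathbb Z^m$ with $\sum_i k_iv_i=0$. These span the hyperplane.

For injectivity, note that for $g \in \mathcal C$, all poles of $g\,dt$ are simple and lie above exits. If all residues vanish, then $g\,dt$ is a regular differential in genus $0$, and thus $g=0$. Finally, $m \geq 1$ because $t$ has a pole. So the hyperplane has dimension $m-1$.

(c) By (b), the solutions of the first equation are exactly the multiples of $(k_1,\dots,k_m)$. The divisor of $dt$ has degree $-2$ and the order $e_E-1$ at each place $E$. So by (a), the vector $(k_1,\dots,k_m)$ satisfies the second equation. No other multiple does, since $-2 \neq 0$. ∎

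### A.3 Proof of Thm. 11

Fix a clock $s$. All numbers $M$ below will be independent of $s$ and of the runs. As $\mathbb H_0$ is algebraically closed and $s \notin \mathbb H_0$, the clock is transcendental over $\mathbb H_0$. We call $H$ *$M$-algebraic* if
$$\sum_{0 \leq i,j \leq M} c_{ij}\, s^i H^j = 0 \qquad\text{for some } c_{ij} \in \mathbb H_0 \text{ that are not all } 0. \tag{7}$$
Let $\mathcal Q_M = \{\frac ij \mid i,j \in \mathbb Z,\ |i| \leq M,\ 1 \leq j \leq M\}$.

*Step 1: Exponents of algebraic elements.* For $\|X\| \leq 1$, let $\overline X \in \mathbb U$ be the coefficient of $\varepsilon^0$ in $X$. The map $X \mapsto \overline X$ is a ring homomorphism that commutes with $\partial$. In particular, $\partial\overline s = 1$, so $\overline s$ is transcendental over $\mathbb C$.

We embed the algebraic closure of $\mathbb C(\overline s)$ in $\mathbb U$ into the field of Puiseux series in $\overline s$ over $\mathbb C$. Then $\partial$ becomes $d/d\overline s$, because derivations extend uniquely to algebraic extensions. If $\|X\| \leq 1$ and $\overline X$ is algebraic over $\mathbb C(\overline s)$, let $[X]$ be the coefficient of $\overline s^{\,-1}$ in $\overline X$. The map $X \mapsto [X]$ is $\mathbb C$-linear, and $sX \approx a$ implies $[X]=a$. We claim:
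$$\text{If } H \in \mathbb H^\times \text{ is } M\text{-algebraic, then } [\partial H/H] \text{ is defined and lies in } \mathcal Q_M. \tag{8}$$

Multiplying $H$ by a power of $\varepsilon$ changes neither $\partial H/H$ nor $M$-algebraicity. So we can assume $\|H\|=1$, and also $\max_{i,j}\|c_{ij}\| = 1$ in (7). Then $\sum \overline{c_{ij}}\;\overline s^{\,i}\,\overline H^{\,j}=0$ is a non-trivial relation over $\mathbb C$. Thus, $\overline H \neq 0$ is algebraic over $\mathbb C(\overline s)$.

Let $\alpha$ be the order of $\overline H$ as a Puiseux series. Then $[\partial H/H] = \alpha$. Two different non-zero summands of the relation must have the same order. So $i+j\alpha = i'+j'\alpha$ for some $(i,j) \neq (i',j')$, which implies $\alpha \in \mathcal Q_M$.

*Step 2: Proof of (a).* First let $g = Dh/h \in A$ be a cofactor. By Lemma 3, $h$ is algebraic over $K_0(t)$. So there is an $M$ such that the elements $t^ih^j$ with $0 \leq i,j \leq M$ are linearly dependent over $K_0$. We have $D^l(t^ih^j) = h^j\cdot (D+jg)^l(t^i)$. Dividing their Wronskian by a power of $h$ yields
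$$\det\big((D+jg)^l(t^i)\big)_{(i,j),\;0 \leq l<(M+1)^2} \;=\; 0. \tag{9}$$
This is an identity in $A$ in which $h$ no longer occurs. So we can apply any run to it.

Let $\varphi$ be a run with runtime $\rho$. Since $\mathbb H_0$ is algebraically closed, there is a Picard–Vessiot extension of $\mathbb H$, with the same constants $\mathbb H_0$, that contains an $H \neq 0$ with $\partial H = \rho\,\varphi(g)\,H$. By induction on $l$, we get
$$\partial^l\big(\varphi(t)^iH^j\big) = \rho^l\, H^j\,\varphi\big((D+jg)^l(t^i)\big).$$
So by (9), the elements $\varphi(t)^iH^j$ are linearly dependent over $\mathbb H_0$. As $\varphi(t) \in \rho s+\mathbb H_0$, we obtain a relation (7).

Since $s$ is transcendental over $\mathbb H_0$, this relation is a non-trivial polynomial equation for $H$ over $\mathbb H$. As $\mathbb H$ is algebraically closed, we have $H \in \mathbb H$. Hence, $\|\rho\,\varphi(g)\| = \|\partial H\|/\|H\| \leq 1$. Moreover, $[\rho\,\varphi(g)] \in \mathcal Q_M$ by (8).

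Now let $g = \sum_i c_ig_i$ with $c_i \in \mathbb A$ and cofactors $g_i$, and let $M$ be large enough for all $g_i$. Then (4) follows from the ultrametric inequality. Every rate of $g$ has the form $[\rho\,\varphi(g)] = \sum_i c_i\,[\rho\,\varphi(g_i)]$. So it belongs to the finite set $\sum_i c_i\mathcal Q_M$.

*Step 3: Proof of (b).* There is an $M \geq 1$ such that for each $x \in \mathcal V$, the Wronskian of the elements $t^ix^j$ with $0 \leq i,j \leq M$ is $0$ in $A$. Applying a run $\varphi$ shows that $\varphi(x)$ is $M$-algebraic.

For two runs $\varphi$ and $\varphi'$, let $P_1(s,\varphi(x))=0$ and $P_2(s,\varphi'(x))=0$ be relations as in (7). Both have positive degree in their second argument. The resultant of $P_1(s,Y)$ and $P_2(s,Y-Z)$ w.r.t. $Y$ is a non-zero polynomial in $s$ and $Z$ over $\mathbb H_0$. Its degree in each variable is at most $2M^2$, and it vanishes at $Z = \varphi(x)-\varphi'(x)$. So by (8), we have $\mathcal E \subseteq \mathcal Q_{2M^2}$. ∎

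### A.4 Proof of Lemma 12

The map $\varphi_r$ is a field embedding of $F((z))$ into $\mathbb H$, and $s$ is a clock. From $r^e = s$ we get $s\,\partial r = r/e$. Hence,
$$\partial\varphi_r(z^j) = \tfrac je\, r^{j-e}\varepsilon^j = \varepsilon^e\,\varphi_r(Dz^j).$$
All these maps act termwise. So the restriction of $\varphi_r$ to $A$ is a run with runtime $\varepsilon^e$.

(a) For $g = \sum_j g_jz^j$, we have
$$\rho\,\varphi_r(g) = \sum_j \iota(g_j)\,r^j\varepsilon^{j+e} \qquad\text{and}\qquad g\,dt = e\sum_j g_j z^{j+e-1}\,dz.$$
So both conditions state that $g_j=0$ for all $j<-e$. In that case, the residue is $v = e\,g_{-e}$, and $s\rho\,\varphi_r(g) \approx \iota(g_{-e})\,s\,r^{-e} = \iota(v)/e$.

(b) An element of $\mathbb H$ with the leading term $\gamma\, r^j\varepsilon^j$ for $\gamma \in \mathbb C^\times$ has the exponent $j/e$. For $\varphi_r(x)$, we have $j = \operatorname{ord}_E(x)$.

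(c) Let $\ell$ be a prime divisor of $e$. Since $KF$ contains an element of order $1$, some $x \in \mathcal V$ is not in $F((z^\ell))$. Let $\gamma z^j$ be the first non-zero term of $x$ with $\ell \nmid j$, and let $\zeta\in\mathbb C$ be a primitive $\ell$-th root of unity.

We have $(\zeta r)^e = s$, so $\varphi_{\zeta r}$ is a run as well. The leading term of $\varphi_r(x)-\varphi_{\zeta r}(x)$ is $\iota(\gamma)(1-\zeta^j)\,r^j\varepsilon^j$. Thus, $j/e \in \mathcal E$. As $\ell \nmid j$, the full power of $\ell$ in $e$ divides the denominator of $j/e$, and hence it divides $p$. This holds for all prime divisors $\ell$ of $e$. ∎

### A.5 Proof of Lemma 15

Let $\theta(X_1,\dots,X_N)$ be a formula with parameters from $\mathbb A$. We first show that the set of its solutions in $\mathbb C^N \subseteq \mathbb H^N$ is constructible and computable.

We treat the parameters as additional free variables. The theory $T$ is recursively axiomatized. So by Thm. 14, enumerating proofs yields a quantifier-free formula that is equivalent to $\theta$ in $\mathbb H$. On $\mathbb C$, the derivation is zero, and $\|a\| \leq \|b\|$ is equivalent to $a=0 \vee b \neq 0$. Thus, on $\mathbb C^N$ this formula reduces to a Boolean combination of polynomial equations over $\mathbb A$.

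A run is determined by its values on $\mathcal V$. These values have to satisfy the two defining relations $P=0$ and $q\cdot q^{-1}=1$ of $A$, and the equations $\partial\varphi(x) = \rho\,\varphi(Dx)$ for $x \in \mathcal V$. So formulas can quantify over runs, runtimes, and clocks. This proves the claim for $\mathcal E$ and for $\mathcal R(g_1,\dots,g_N)$.

In the same way, we compute the set of all $\vec c$ where $\sum_i c_ig_i$ satisfies (4) for all runs, and the set $S$ of all $(\vec c,a)$ where $a$ is a rate of $\sum_i c_ig_i$. Let $\delta$ be the sum of the degrees of the polynomials in the definition of $S$. For fixed $\vec c$, the truth value of $(\vec c,a) \in S$ is the same for all but at most $\delta$ numbers $a$. So there are finitely many rates iff there are at most $\delta$ of them. This is a first-order condition on $\vec c$ in the field $\mathbb C$, and quantifier elimination for algebraically closed fields finishes the proof. ∎

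### A.6 Proof of Lemma 16

Let $n$ be the degree of $P$ and let $h \in K^\times$. We write $g = Dh/h = \sum_{j<n} g_jy^j$ with $g_j \in \mathbb A(x_1,\dots,x_d)$.

*Local bounds.* We show that for every irreducible $\pi \in R$ and all $j$,
$$\operatorname{ord}_\pi(g_j) \;\geq\; -1-4\operatorname{ord}_\pi(q). \tag{10}$$
Let $\widetilde R$ be the integral closure of $R$ in $K$. As the discriminant of $P$ divides $q$, we have $q\widetilde R \subseteq R[y]$ and $q/P'(y) \in R[y]$. Differentiating $P(y)=0$ yields $q^2Dy \in R[y]$. So $q^2D$ maps $R[y]$ into itself. For $f \in \widetilde R$, it follows that
$$q^3Df = q^2D(qf) - (qf)\cdot qDq \;\in\; R[y].$$
Hence, the derivation $q^3D$ preserves $\widetilde R$ and all its localizations.

As in (6), the element $q^3g$ therefore has at most a simple pole at each height one prime of $\widetilde R$ above $\pi$. So $\pi q^3g$ is integral over the localization $R_{(\pi)}$. Thus, $\pi q^4g \in R_{(\pi)}[y]$, which proves (10).

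The same argument applies at infinity. Fix $i$ and let $R_i$ result from $R$ by replacing the generator $x_i$ by $\pi = 1/x_i$. Let $\beta$ be the largest degree in $x_i$ of a coefficient of $P$. Then $y/x_i^\beta$ is integral over $R_i$. We compute a polynomial $q_i \in R_i$ that plays the role of $q$ for this presentation of $(K,D)$. The coefficients of $g$ w.r.t. the powers of $y/x_i^\beta$ are $g_jx_i^{\beta j}$, and $-\operatorname{ord}_\pi$ is the degree in $x_i$. So (10) yields
$$\deg_{x_i}(g_j) \;\leq\; b_i, \qquad\text{where } b_i = 1+4\operatorname{ord}_{1/x_i}(q_i).$$

*Global bound.* If $g$ is a cofactor, then $g \in A$, and so $g_j \in R[q^{-1}]$. Applying (10) to the factors $\pi$ of $q$ shows $q^5g_j \in R$. The degree of this polynomial in $x_i$ is at most $b_i+5\deg_{x_i}(q)$. So we can choose $\mathcal W$ as the span of all $q^{-5}x_1^{\alpha_1}\cdots x_d^{\alpha_d}y^j$ with $0 \leq j<n$ and $0 \leq \alpha_i \leq b_i+5\deg_{x_i}(q)$. ∎

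### A.7 Proof of Thm. 17

The inclusion "$\subseteq$" holds by Lemma 16 and Thm. 11 (a).

For the other inclusion, let $g \in \mathcal W$ be tame. The field $F$ has finite transcendence degree over $\mathbb A$, so it embeds into $\mathbb C$ over $\mathbb A$. By Lemma 12 (a), the differential $g\,dt$ has at most a simple pole at every point.

Let $v \in F$ be its residue at some point. If $v \notin \mathbb A$, then $v$ is transcendental over $\mathbb A$, and we can choose $\iota$ such that $\iota(v)$ is any given transcendental number. Then $g$ would have infinitely many rates by Lemma 12 (a). So all residues are in $\mathbb A$.

As $g\,dt$ is defined over $K_0 \supseteq \mathbb A$, all points above the exit $E_i$ therefore have the same residue $v_i$. There are no further poles, by $g \in A$ and Lemma 7 (a). So the residue theorem yields $\sum_i k_iv_i=0$.

By Lemma 7 (b), there is a $g' \in \mathcal C$ with the same residues. Then $(g-g')\,dt$ is a regular differential in genus $0$. Hence, $g = g' \in \mathcal C$. ∎

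### A.8 Proof of Thm. 19

By Thm. 11, the sets $\mathcal R = \mathcal R(g_1,\dots,g_N)$ and $\mathcal E \subseteq \mathbb Q$ are finite. As $\mathcal R$ is constructible, we have $\mathcal R \subseteq \mathbb A^N$. So $B$ is defined.

By Lemma 7 (b), there are exactly $N+1$ exits $E_i$. Let $e_i = e_{E_i}$ and
$$\vec a_i = \tfrac1{e_i}\big(\operatorname{res}_{E_i}(g_1),\dots,\operatorname{res}_{E_i}(g_N)\big).$$
By Lemma 12 (a) and (c), we have $\vec a_i \in \mathcal R$ and $e_i \mid p$. By Lemma 7 (c), these pairs form a candidate with the solution $k_i = \deg(E_i)$. Hence, $\sum_i \deg(E_i) \leq \kappa$.

Let $x \in \mathcal V$ be non-zero. All its poles are exits, and Lemma 12 (b) yields $|\operatorname{ord}_{E_i}(x)| \leq p\cdot\max\{|a| \mid a \in \mathcal E\}$. Thus,
$$\deg(x) \;\leq\; \sum_i \deg(E_i)\cdot|\operatorname{ord}_{E_i}(x)| \;\leq\; B.$$
Now both claims follow from Lemma 3. ∎

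### A.9 Proof of Thm. 21

(a) We first show that all four steps of the procedure are effective.

In Step 1, Lemmas 15 and 16 yield the tame elements of $\mathcal W$ as a constructible set. The first-order theory of $\mathbb A$ is decidable. So we can test whether this set is a vector space, and in that case, we can successively choose elements outside the span of the previous ones. Step 2 is effective by Lemma 15. Step 3 solves finitely many linear systems.

In Step 4, we write $\mathtt{cl}(x) = U_x(u)/V_x(u)$ for each $x \in \mathcal V$. Here, $U_x$ and $V_x$ are polynomials of degree at most $B$ with unknown coefficients, where $U_x(0)=x$ and $V_x(0)=1$. We require that these functions satisfy the two defining relations of $A$, that Def. 2 (2) holds for all $f \in \mathcal V$, and that $\frac{d}{du}\mathtt{cl}(t) \neq 0$. By the Leibniz rule, Def. 2 (2) then holds for all $f \in A$. For explicit closed forms, we also require $\mathtt{cl}(t)=t+u$. Comparing coefficients yields a Boolean combination of finitely many polynomial equations over $K$. By elimination theory, one can decide whether it has a solution in $\overline K$ and compute one.

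If Step 4 succeeds, then it has found a closed form. Conversely, assume that a closed form exists. Then Step 1 computes a basis of $\mathcal C$ by Thm. 17, and Step 2 does not answer "no" by Thm. 11. Finally, Step 4 succeeds by Thm. 19. The same holds for explicit closed forms.

(b) Let $(K,D)$ be the system of the ODE. If it embeds into $(L(t),\frac d{dt})$ over $\mathbb A(t)$, then $K$ and $L$ are linearly disjoint over $K_0$. So $[K:K_0(t)] = [KL:L(t)] = 1$. Conversely, if $K = K_0(t)$, then the identity is such an embedding for $L=K_0$.

So by Lemma 3 (b), a rational general solution exists iff there is an explicit closed form. This is decidable by the proof of (a). Given an explicit closed form, let $\tau$ be a new variable for the time and substitute $u = \tau-t$. The result is an embedding of $(K,D)$ into $(\overline K(\tau),\frac{d}{d\tau})$ that maps $t$ to $\tau$. Hence, the image of $Y_0$ is a rational general solution. ∎
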